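\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Random lifts and testing triangle-freeness]{Random lifts and an $n^{2/3-o(1)}$ lower bound for testing triangle-freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Since the work of Alon, Kaufman, Krivelevich and Ron, the best lower bound on the number of queries needed to test triangle-freeness in general $n$-vertex graphs of average degree $d\geq1$ has been of order $n^{1/2}$.
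We prove that $n^{2/3-o(1)}$ queries are needed.
This holds for adaptive testers with two-sided error, and with any fixed non-bipartite graph in place of the triangle.
The proof shows that an algorithm exploring a random lift of a Ruzsa--Szemer\'edi graph learns little about its arithmetic structure, even after finding polynomially many cycles.

For inputs of maximum degree $O(d)$, we deduce that the query complexity of testing triangle-freeness is $\Theta(d)$ up to $d=n^{2/3-o(1)}$.
For unrestricted inputs, we raise the lower bound valid at all densities up to $d=n^{1-o(1)}$ from $n^{1/3}$ to $n^{4/9-o(1)}$, and we give a tester which is optimal for $d\leq n^{1/17}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Testing subgraph-freeness}

A tester for $F$-freeness inspects a small part of a large graph, and has to distinguish $F$-free graphs from those in which a constant proportion of the edges must be deleted to destroy all copies of $F$.
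A constant number of queries is enough for dense graphs, by the removal lemma, and also for graphs of bounded degree (see~\cite{Alon,GR}).
Much less is understood in the general graphs model of Kaufman, Krivelevich and Ron~\cite{KKR}, where the input may have any density and the tester may ask degree, neighbour and pair queries.

The basic case is that of the triangle.
For $n$-vertex inputs of average degree $1\leq d\leq n^{1-o(1)}$, Alon, Kaufman, Krivelevich and Ron~\cite{AKKR} showed that the query complexity lies between
\[
\Omega\left(\max\left\{\sqrt{\frac nd},\ \min\left\{d,\frac nd\right\},\ n^{-o(1)}\min\left\{\sqrt d,\frac{n^{2/3}}{d^{1/3}}\right\}\right\}\right)
\quad\text{and}\quad
\tilde O\left(\min\left\{\sqrt{nd},\frac{n^{4/3}}{d^{2/3}}\right\}\right).
\]
In particular, they obtained a lower bound of $\Omega(n^{1/3})$ throughout this range.
They also showed that $O(d)$ queries suffice if the maximum degree is $O(d)$, and that this is optimal for $d\leq\sqrt n$.
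For some values of $d$, these bounds were improved by Gugelmann~\cite{Gug} to $\Omega(\min\{(nd)^{1/3},n/d\})$ and by Rast~\cite{Rast} to $O(\max\{(nd)^{4/9},n^{2/3}/d^{1/3}\})$ (we quote both results from~\cite{Levi}).
Levi~\cite{Levi} gave a tester whose complexity is essentially linear in the arboricity, with matching lower bounds for arboricity $O(\sqrt n)$.
See~\cite{LM} for a recent account.

Espuny D\'iaz, Joos, K\"uhn and Osthus~\cite{EJKO} considered more general graphs and hypergraphs $F$.
Using estimates for edge correlations in random regular hypergraphs, they proved lower bounds for one-sided error testers; for graphs, these are at most $\min\{d,n/d\}$.
They asked for better bounds, and for an extension to two-sided error.

None of the above lower bounds is of larger order than $\sqrt n$.
Our main result (see Theorem~\ref{thm:sparse}) is the following:
\begin{equation}\label{eq:main}
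\begin{minipage}[c]{0.82\textwidth}\em
for every non-bipartite graph $F$, testing $F$-freeness in $n$-vertex graphs of average degree at least $1$ requires $n^{2/3}e^{-O(\sqrt{\log n})}$ queries, even if the tester is adaptive and has two-sided error.
\end{minipage}
\end{equation}
More precisely, up to $d=n^{2/3-o(1)}$ we show that $\Omega(d)$ queries are needed for inputs of maximum degree $O(d)$.
For triangles, this determines the query complexity up to a constant factor, and it shows that the linear dependence on the arboricity in~\cite{Levi} is necessary up to arboricity $n^{2/3-o(1)}$.
If the maximum degree is unrestricted, we obtain the lower bound $(nd)^{2/5-o(1)}$ in the same range.
We also improve the known bounds by a polynomial factor for larger $d$ (see Theorem~\ref{thm:dense}).
Altogether, $n^{4/9-o(1)}$ queries are needed at every average degree up to $n^{1-o(1)}$ (see Corollary~\ref{cor:all}).
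In this range, our results answer the question of~\cite{EJKO} on two-sided error for all non-bipartite graphs $F$.

In the other direction, we show that triangle-freeness can be tested with $O(\sqrt{n/d}+(nd)^{4/9})$ queries (see Theorem~\ref{thm:upper}).
The exponent $4/9$ is that of Rast; the new feature is the first term, which makes the bound optimal for $d\leq n^{1/17}$.
We do not determine the worst case over all $d\geq1$.
Its exponent, which the bounds of~\cite{AKKR} place in $[1/2,6/7]$, is now known to lie in $[2/3,4/5]$, and it would be very interesting to know whether it equals $2/3$.

\subsection{Random lifts}

There are two obstacles to lower bounds beyond $\sqrt n$.
First, in a random graph of degree $d\gg\sqrt n$ each edge lies in many triangles, and one of them can be found with $O(n/d)$ queries.
This can be avoided by using the graphs of Ruzsa and Szemer\'edi~\cite{RS}, in which each edge lies in a unique triangle, as was already done in~\cite{AKKR}.
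However, the vertices of such a graph carry arithmetic labels which tell where the triangles are.
This leads to the second obstacle: after $\sqrt n$ queries an algorithm starts to find cycles, and cycles give information about the labels.

Our hard instances come from a dense Ruzsa--Szemer\'edi graph $H$ on about $n^{2/3}$ vertices.
We replace each vertex by $K\approx n^{1/3}$ copies, and each triangle by $K$ random disjoint triangles.
The \emph{label} of a vertex is the vertex of $H$ from which it arose.
An algorithm asking $Q\approx n^{2/3}$ queries can close about $Q/K$ cycles.
Our main task is to show that the resulting information is confined to a set of $n^{o(1)}Q/K$ `pinned' vertices.
We choose these so that they cut the discovered graph into small trees, each attached to them by at most two edges.
Given everything else, such a tree is distributed almost like a branching random walk (Lemma~\ref{lem:labels}).
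Conversely, given all labels, a switching argument bounds the probability of each undiscovered edge (Lemma~\ref{lem:edges}).
Together, these estimates show that finding a triangle requires a birthday collision among the labels of the pinned vertices, and there are too few of them for this.

Lower bounds against algorithms that find many cycles have been proved for other problems by Chen, Randolph, Servedio and Sun~\cite{CRSS} and by Behnezhad, Roghani and Rubinstein~\cite{BRR}.
These works also control what cycles reveal about hidden vertex labels, for different constructions.

\subsection{Outline of the paper}

Section~\ref{sec:systems} describes our constructions and a game in which a player searches them for a planted cycle.
In Section~\ref{sec:explore}, which is the core of the paper, we show that this game is hard to win.
In Section~\ref{sec:testing} we deduce the lower bounds for testers and then prove the upper bound.

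\subsection{Definitions and notation}

We write $[n]\coloneqq\{1,\dots,n\}$, and logarithms are natural.
An algorithm accesses a graph by asking for the degree of a vertex, for the $i$-th neighbour of a vertex (in an arbitrary fixed order), or whether two vertices are adjacent.
A graph with $m$ edges is \emph{$\eps$-far} from being $F$-free if at least $\eps m$ edges must be deleted to make it $F$-free.
An \emph{$\eps$-tester} is a randomised adaptive algorithm which accepts $F$-free graphs and rejects $\eps$-far graphs, each with probability at least $2/3$.
It has \emph{one-sided error} if it never rejects an $F$-free graph.

Let $q_F(n,d,\eps)$ be the least number of queries of an $\eps$-tester for inputs with $n$ vertices and $\lfloor nd/2\rfloor$ edges.
Define $q^*_F(n,d,\eps)$ in the same way for inputs which, in addition, have maximum degree at most $4d$.
Thus $q_F^*\leq q_F$.
Implicit constants may depend on $F$; a dependence on $\eps$ is shown by a subscript.

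\section{Systems of lines}\label{sec:systems}

From now until the end of Section~\ref{sec:denser}, fix a non-bipartite graph $F$.
Let $F_0$ be its \emph{core}, that is, a minimal subgraph of $F$ to which $F$ has a homomorphism.
Then $F_0$ is non-bipartite, has no isolated vertices, and every homomorphism from $F_0$ to itself is an automorphism.
We take $V(F_0)=[k]$, numbered so that $1,2,\dots,g$ is an odd cycle.
The use of cores here follows Alon~\cite{Alon}.
Little is lost by thinking of $F_0$ as a triangle.

\subsection{Constructions}

An \emph{$(N,D)$-system} consists of $N$ vertices of each \emph{type} $i\in[k]$ and a family of vertex sets, called \emph{lines}, with the following properties.
Each line contains exactly one vertex of each type, two lines share at most one vertex, and each vertex lies on $D$ lines.
We view a system as a graph by joining two vertices of types $i$ and $j$ if they lie on a common line and $ij\in E(F_0)$.
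Thus, if $ij\in E(F_0)$, each vertex of type $i$ has exactly $D$ neighbours of type $j$.
Three vertices are \emph{collinear} if they are distinct and lie on a common line.
Note that two vertices are collinear with at most one vertex of any given type.
The system is \emph{clean} if every cycle $x_1\dots x_g$ in which each $x_i$ has type $i$ is contained in a line.

We need the following version of Behrend's construction~\cite{Behrend}.
It follows from \cite[Lemma~3.1]{Alon}, which gives such a set of size $xe^{-O(\sqrt{\log x})}$ in $[x]$, by choosing a prime $M$ between $gx$ and $2gx$.

\begin{lemma}\label{lem:behrend}
For every sufficiently large integer $b$, there are a prime $M\leq be^{O(\sqrt{\log b})}$ and a set $B\subseteq\ZZ_M$ of size $b$ such that every solution of $s_1+\dots+s_{g-1}=(g-1)s_g$ in $B$ satisfies $s_1=\dots=s_g$.
\end{lemma}

Given $b$, $M$ and $B$ as above, let $H$ have vertex set $[k]\times\ZZ_M$ and lines
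\[
\{(i,a+is):i\in[k]\}\qquad(a\in\ZZ_M,\ s\in B).
\]
As $M>k$ is prime, $H$ is an $(M,b)$-system.
If $(1,a_1),\dots,(g,a_g)$ is a cycle, then $a_{i+1}-a_i=s_i$ for $i<g$ and $a_g-a_1=(g-1)s_g$, where $s_1,\dots,s_g\in B$.
So all $s_i$ are equal, which shows that $H$ is clean.

Let $J$ be a clean $(K,D)$-system.
We define a random system $H[J]$ on $V(H)\times[K]$.
The set $\{x\}\times[K]$ is the \emph{fibre} of $x$; its vertices have \emph{label} $x$ and the same type as $x$.
For each line $\{x_1,\dots,x_k\}$ of $H$, where $x_i$ has type $i$, we place a copy of $J$ on the corresponding fibres.
To do so, for each $i$ we identify the vertices of type $i$ in $J$ with the fibre of $x_i$ by a uniformly random bijection.
All these bijections are independent.
We call the copies of $J$ \emph{blocks}.

Two blocks share at most one fibre, so $H[J]$ is an $(MK,bD)$-system.
It is clean: a cycle with types $1,\dots,g$ lies in one block since $H$ is clean, and then in one line since $J$ is clean.
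If $J$ consists of $K$ disjoint lines, we call $H[J]$ the \emph{random $K$-lift} of $H$.
In a lift, the neighbours of any vertex have distinct labels.

\subsection{The exploration game}

Let $G$ be a random $(N,D)$-system on a fixed vertex set.
Let $V$ be a set of \emph{names}, $N$ of each type, and let $\pi\colon V\to V(G)$ be a uniformly random type-preserving bijection, independent of $G$.
We speak of names as vertices; their adjacencies and labels are those of their images under $\pi$.
An \emph{explorer} knows the types, but not $G$ or $\pi$.
It maintains a set $W\subseteq V$ of \emph{seen} vertices, which is initially empty.
In each step it does one of the following:
\begin{itemize}
\item it adds a vertex of its choice to $W$;
\item it asks whether two seen vertices are adjacent (a \emph{pair step});
\item it chooses a seen vertex $v$ and receives a uniformly random neighbour of $v$, which is added to $W$ if it is not yet there (a \emph{sampling step} at $v$).
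\end{itemize}
The sequence of steps and answers so far is the \emph{history}.
It determines a set $E$ of \emph{known edges} and a set of \emph{known non-edges}.
We may assume that no pair step concerns a known edge or known non-edge.
The explorer \emph{wins} as soon as $E$ contains a cycle which lies in a single line.
We say that $G$ is \emph{$Q$-hard} if every explorer making at most $Q$ steps wins with probability at most $1/10$.
By averaging, it suffices to consider deterministic explorers.

A sampling step at $v$ returns each neighbour with probability $1/\deg(v)$, which depends only on the type of $v$.
This gives the following fact.
\begin{equation}\label{eq:posterior}
\begin{minipage}[c]{0.82\textwidth}\em
Conditioning $(G,\pi)$ on a history is the same as conditioning on the known edges being edges and the known non-edges being non-edges.
\end{minipage}
\end{equation}

\section{Exploring random lifts}\label{sec:explore}

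Throughout this section, $b$ is sufficiently large, $M$ and $H$ are as in Section~\ref{sec:systems}, and
\[
\beta\coloneqq b/M,\qquad L\coloneqq\lceil12\beta^{-2}\log(2M^2)\rceil=e^{O(\sqrt{\log b})}.
\]
Our main aim is to prove the following result.
A simpler companion, which is useful for very dense graphs, is given in Section~\ref{sec:composed}.

\begin{theorem}\label{thm:lift}
There is $c=c(F)>0$ such that, if $(\log M)^2\leq K\leq b^{2/3}$, then the random $K$-lift of $H$ is $Q$-hard for
\[
Q\coloneqq\left\lfloor c\min\left\{b,\ \frac{Kb^{1/2}}{L},\ \frac{K^{5/3}b^{1/3}}{L}\right\}\right\rfloor.
\]
\end{theorem}

In Sections~\ref{sec:pseudo}--\ref{sec:count}, $G$ is this lift and $N\coloneqq MK$.
We fix a deterministic explorer which makes at most $Q$ steps, so $|W|\leq Q$.
We first choose a small constant $\gamma>0$, and then choose $c$ small compared to $\gamma$.
Implicit constants never depend on $c$.
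Note that $K\leq Q\leq b/2$.

\subsection{Codegrees and mixing}\label{sec:pseudo}

Given a walk $i_0\dots i_r$ in $F_0$, the \emph{random walk with types $i_0,\dots,i_r$} in $G$ starts at a given vertex of type $i_0$, and in its $j$-th step moves to a uniformly random neighbour of type $i_j$.
We call $G$ \emph{good} if
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} any two distinct vertices have at most $3b/K$ common neighbours of each type, and
\item\label{G2} every such random walk of length $r\geq L$ ends at each vertex of type $i_r$ with probability between $1/(2N)$ and $3/(2N)$.
\end{enumerate}

\begin{lemma}\label{lem:good}
The probability that $G$ is not good is at most $e^{-b^{1/4}}$.
\end{lemma}

\begin{proof}
Two vertices with the same label have no common neighbour.
Consider two vertices with distinct labels $x,y$, and a type $j$.
There are at most $b$ common neighbours $z$ of $x$ and $y$ of type $j$ in $H$, and at most one of them is collinear with $x$ and $y$.
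The fibre of any other $z$ contains a common neighbour of our two vertices with probability $1/K$.
These events depend on disjoint pairs of blocks, so they are independent.
By Chernoff's bound, \ref{G1} fails with probability $O(N^2e^{-b/(3K)})$.

For $ij\in E(F_0)$, let $P$ be the doubly stochastic $N\times N$ transition matrix from type $i$ to type $j$.
On vectors with zero sum, the norm of $\EE P$ is
\[
\max_{t\in\ZZ_M\setminus\{0\}}\ \max_{\theta\in\mathbb R}\ \frac1b\sum_{s\in B}\cos\big(2\pi(ts/M-\theta)\big).
\]
At most $b/2+1$ of the points $ts/M$ lie within distance $\beta/4$ of $\theta$ modulo $1$.
Each other point contributes at most $\cos(\pi\beta/2)\leq1-\beta^2/2$ to the sum.
Hence this norm is at most $1-\beta^2/6$.

We now use matrix concentration, as Oliveira~\cite{Oliveira} does for random lifts of graphs.
The matrix Bernstein inequality \cite[Theorem~1.6]{Tropp} states that, if $Z_e$ are independent $N\times N$ matrices of mean zero and norm at most $1$, and both $\sum\EE Z_eZ_e^{\mathsf T}$ and $\sum\EE Z_e^{\mathsf T}Z_e$ have norm at most $b$, then
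\[
\PP\left[\left\|\sum Z_e\right\|\geq t\right]\leq2N\exp\left(-\frac{t^2}{2(b+t/3)}\right).
\]
The matrix $b(P-\EE P)$ is such a sum.
Indeed, it has one term for each edge $e$ of $H$ between types $i$ and $j$, namely a centred random permutation matrix between the two fibres of $e$, and each fibre is involved in $b$ terms.
Take $t=b^{2/3}$.
With probability at least $1-2Ne^{-b^{1/3}/3}$, the norm of $P$ on vectors with zero sum is at most $1-\beta^2/6+b^{-1/3}\leq1-\beta^2/12$.
If this holds for all $ij$, then each entry of a product of at least $L$ such matrices is within $e^{-L\beta^2/12}\leq1/(2N)$ of $1/N$.
This gives \ref{G2}.
\end{proof}

\subsection{Edge correlations given the labels}

A step \emph{closes} the pair $uv$ if $u$ and $v$ were both seen before the step and $uv$ becomes a known edge in it.
Two seen vertices are \emph{linked} if they are joined by a path of known edges whose labels all lie on one line of $H$.
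Since the lines of a block are disjoint, this is equivalent to being joined by a path of known edges inside one line of $G$.
Thus the explorer wins precisely when it closes a linked pair.

We say that the history is \emph{crowded} if more than $K/(2k)$ seen vertices have the same label.
A closing step is \emph{ordinary} if, just before it, the history is not crowded and the pair being closed is not linked.

The history determines what the explorer asks next.
For a pair $uv\notin E$ of seen vertices, let $\omega(uv)\coloneqq1$ if the next step is a pair step at $uv$, let $\omega(uv)\coloneqq1/b$ if it is a sampling step at $u$ or $v$, and let $\omega(uv)\coloneqq0$ otherwise.
Given $G$, $\pi$ and the history, the next step closes $uv$ with probability at most $\omega(uv)$.
Moreover, $\sum_{uv}\omega(uv)\leq1$.

\begin{lemma}\label{lem:edges}
The probability that the history ever becomes crowded is $o(1)$.
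Furthermore, given the history and the labels of all vertices in $V$, the probability that the next step is an ordinary closing step at $uv$ is at most $2\omega(uv)/K$.
\end{lemma}

\begin{proof}
Condition on $G$, the history and $\pi|_W$.
A sampling step returns a vertex with a prescribed label with probability at most $1/b$.
A vertex which the explorer adds to $W$ has this label with probability at most $K/(N-Q)\leq2/b$.
Hence, with $j\coloneqq\lceil K/(2k)\rceil$, the history becomes crowded with probability at most $kM\binom Qj(2/b)^j\leq kM/j!=o(1)$.

For the second statement, suppose that the history is not crowded and $u,v$ are not linked.
It suffices to show that $uv$ is an edge with conditional probability at most $2/K$.
We may assume that the labels of $u$ and $v$ are adjacent in $H$, so that they determine a block.
By \eqref{eq:posterior}, this block (viewed on $V$) is a uniformly random partition of its $k$ fibres into $K$ lines, subject to being consistent with the known edges and non-edges.

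Let $A$ consist of $v$ and all vertices joined to $v$ by a path of known edges in this block.
Then $u\notin A$.
Consider a consistent partition in which $u$ and $v$ lie on the same line; this line contains $A$.
At least $K/2$ lines of the partition contain no seen vertex.
Choose one of these, and exchange the vertices of $A$ with its vertices of the same types.
The new partition separates $u$ from $v$.
It is consistent, because no known edge of the block leaves $A$ and no new pair of seen vertices lies on a common line.
The old partition is recovered by exchanging $A$ with the vertices of the same types on the line of $u$.
So $u$ and $v$ lie on a common line in at most a $2/K$ proportion of the consistent partitions.
\end{proof}

\subsection{Label correlations given the edges}

Let $w\coloneqq\gamma K$.
Given $R\subseteq W$, a \emph{piece} is a component of the graph $(W,E)-R$.
The \emph{weight} of a vertex is one plus the number of known non-edges at it, and the weight of a piece is the sum of the weights of its vertices.
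We call $R$ \emph{admissible} if every piece $T$ satisfies the following:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $T$ is a tree, and at most two known edges join $T$ to $R$;
\item\label{A2} if there are two such edges, then the \emph{spine} of $T$, which consists of these edges and the path between them in $T$, has length at least $4L$;
\item\label{A3} $T$ has weight at most $w+2$.
\end{enumerate}
The two ends of a spine lie in $R$ and are allowed to coincide.

\begin{lemma}\label{lem:pin}
One can maintain a growing set $R\subseteq W$ of \emph{pinned} vertices, which depends only on the history and is updated at the end of each step, so that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $R$ is admissible after each update. After a non-closing step, it is also admissible before the update.
\item If an update adds the set $P$ to $R$, then $|P|=O(L)$, and $O(L)$ known edges inside $R\cup P$ meet $P$.
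\item At most $6Q/w$ non-closing steps change $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{cut} a piece $T$ at one of its vertices $v$, add $v$ to $R$.
If $T$ has a spine, also add the vertex of the spine which is closest to $v$ in $T$.
The resulting pieces satisfy \ref{A1}, and at most three of them have a spine.
Whenever one of these spines is shorter than $4L$, add all its vertices to $R$; each piece created by this is joined to $R$ by a single edge.
So a cut preserves \ref{A1} and \ref{A2}, and adds at most $12L+2$ vertices to $R$.

We shall ensure that all weights of pieces are at most $w$ after each update.
If a step closes $uv$, we cut at $u$ and then at $v$ (skipping a vertex which is already pinned), and only then add $uv$ to $E$.
The new edge lies inside $R$, so it does not affect the pieces.
Any other step adds an isolated vertex, a leaf, a non-edge or nothing.
It preserves \ref{A1} and \ref{A2}, merges no pieces, and increases their total weight by at most $2$.
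At most two pieces now have weight greater than $w$.
We cut each of them at a weighted centroid, that is, a vertex whose deletion leaves components of at most half the total weight.
The resulting pieces have weight at most $w/2+1$.
This proves (i).
Each update involves at most two of the previous pieces, so (ii) follows from \ref{A1}.

For (iii), consider the sum of $\max\{0,\operatorname{weight}(T)-w/2-1\}$ over all pieces $T$.
It is initially zero, grows by at most $2$ in each step, and does not grow under cuts.
Each cut at a centroid reduces it by at least $w/2-1\geq w/3$.
So there are at most $6Q/w$ such cuts.
\end{proof}

The next lemma is the key estimate.
It says that collinear labels are unlikely unless all three vertices involved are pinned, however many cycles the explorer has found.

\begin{lemma}\label{lem:labels}
Fix a history of at most $Q$ steps and an admissible set $R$.
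Let $S\not\subseteq R$ be a set of three seen vertices.
Given the history, a good outcome of $G$ and $\pi|_R$, the labels of the vertices in $S$ are collinear with probability at most $12/b$.
\end{lemma}

\begin{proof}
Let $T$ be a piece which meets $S$, and condition also on $\pi|_{W\setminus T}$.
Call a map $W\to V(G)$ \emph{valid} if it agrees with $\pi$ outside $T$, preserves types, is injective, and sends known edges to edges and known non-edges to non-edges.
By \eqref{eq:posterior}, $\pi|_W$ is a uniformly random valid map.

We compare it with a simpler random map $\psi$.
This agrees with $\pi$ on $W\setminus T$, whose vertices we regard as already placed.
The vertices of $T$ are placed in two stages.
\begin{enumerate}[label=\arabic*.]
\item If $T$ has a spine $v_0\dots v_r$, place it along a random walk with the appropriate types from $\pi(v_0)$, conditioned to end at $\pi(v_r)$.
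If no known edge joins $T$ to $R$, fix a \emph{root} in $T$ and place it at a uniformly random vertex of its type.
Otherwise, do nothing.
\item Fix an order of the remaining vertices in which each vertex $u$ has exactly one previously placed known neighbour $u^-$.
Choose $\psi(u)$ uniformly among those neighbours of $\psi(u^-)$ which have the type of $u$ and are not occupied by a previously placed known neighbour of $u^-$.
\end{enumerate}
In Stage~2 there are always at least $b-Q\geq b/2$ choices.
The number of choices for $u$ is the same along all valid outcomes, and Stage~1 is uniform on its outcomes.
Hence all valid maps are equally likely, and $\pi|_W$ is distributed as $\psi$ conditioned on being valid.

Consider an event which depends on the images of at most three vertices, not all outside $T$.
We claim that, at the cost of a factor $3$ in its probability, we may assume the following about the last of these vertices to be placed, say $u$:
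\begin{equation}\label{eq:seq}
\begin{minipage}[c]{0.82\textwidth}\em
either $u$ is the root or, given all earlier choices, $\psi(u)$ is uniform on at least $b/2$ neighbours of $\psi(u^-)$, where $u^-$ is a known neighbour of $u$ placed earlier.
\end{minipage}
\end{equation}
This is clear unless $u$ is placed as part of a spine.
In that case, by \ref{A2}, the spine has a subpath of length at least $L$ with none of our vertices in its interior.
Omit this interior.
By \ref{G2}, each placement of the rest of the spine is at most $3$ times as likely as it is under two independent unconditioned random walks from $\pi(v_0)$ and $\pi(v_r)$.
If these walks are generated one vertex at a time, then all their vertices satisfy \eqref{eq:seq}.
This proves the claim.

Apply the claim to $S$.
The labels of two vertices of $S$ leave at most one label for $u$ which makes the three labels collinear.
The label of the root is uniform on $M$ values, and the neighbours of any vertex have distinct labels.
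So the labels of $\psi(S)$ are collinear with probability at most $6/b$.
It remains to show that $\psi$ is valid with probability at least $1/2$.

Let $u,v$ be distinct seen vertices, not both outside $T$.
We apply the claim to them, and let $u$ be the one placed later.
The following estimates hold with absolute implicit constants, both for $\psi$ and for the unconditioned walks above.
\begin{enumerate}[label=(\alph*)]
\item We have $\PP[\psi(u)=\psi(v)]=O(1/b)$. This is immediate from \eqref{eq:seq}.
\item If $uv\notin E$, then $\psi(u)$ and $\psi(v)$ are adjacent with probability $O(1/K)$.
For the root, the probability is at most $b/N\leq1/K$.
Otherwise $u^-\neq v$, so $\psi(u^-)=\psi(v)$ has probability $O(1/b)$ by (a) (or probability zero, if both vertices are outside $T$).
If $\psi(u^-)\neq\psi(v)$, then \ref{G1} and \eqref{eq:seq} give the bound $6/K$.
\item Call the pair $uv$ \emph{exceptional} if it contains the root or a vertex of $T$ with a known neighbour in $R$, or if $u$ and $v$ are at distance two on the spine.
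If $uv$ is not exceptional, then $\PP[\psi(u)=\psi(v)]=O(1/(Kb))$.
Indeed, here $u^-\in T$, and we may assume $v\neq u^-$.
If $u^-v\in E$, then $u$ is placed in Stage~2, since $uv$ is not exceptional, and so $\psi(u)\neq\psi(v)$ by construction.
If $u^-v\notin E$, then $\psi(u)=\psi(v)$ requires $\psi(u^-)$ and $\psi(v)$ to be adjacent, and the bound follows from (b) and \eqref{eq:seq}.
\end{enumerate}
There are $O(Q)$ exceptional pairs.
By \ref{A3}, at most $(w+2)Q$ pairs of seen vertices and at most $w+2$ known non-edges meet $T$.
As $\psi$ always sends known edges to edges, it fails to be valid with probability
\[
O\left(\frac Qb+\frac{wQ}{Kb}+\frac wK\right)=O(c+\gamma).
\]
This is at most $1/2$ by our choice of $\gamma$ and $c$.
\end{proof}

\subsection{Counting collinear triples}\label{sec:count}

We now combine the two correlation estimates.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
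Let $\rho\coloneqq\lceil100Q/K\rceil=O(Q/K)$, and halt the explorer after its $\rho$-th closing step.
Let $R$ be as in Lemma~\ref{lem:pin}.
Then $|R|=O(L\rho)$ throughout.
The edges found in non-closing steps form a forest, so $R$ spans $O(L\rho)$ known edges.

Call a triple of seen vertices \emph{aligned} if its labels are collinear.
It is \emph{born} at the end of the step in which its last vertex is pinned, provided that this step is non-closing or ordinary.
We claim that, if the original explorer wins, then one of the following occurs for the halted explorer:
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} the history becomes crowded, or there are $\rho$ ordinary closing steps;
\item\label{E2} some step closes a linked pair which was not contained in $R$ before the step;
\item\label{E3} some aligned triple spans a known edge when it is born;
\item\label{E4} some aligned triple is born, and two of its pairs are later closed in ordinary steps.
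\end{enumerate}
Suppose that \ref{E1} and \ref{E2} fail.
Then the halted explorer reaches the winning step, and all earlier closing steps are ordinary.
Just before the winning step, two non-consecutive ends of a known path inside one line are pinned.
This path has length less than $k\leq4L$, so by \ref{A1} and \ref{A2} all its vertices are pinned.
Three consecutive vertices of the path form an aligned triple spanning two known edges.
So \ref{E3} or \ref{E4} holds, as claimed.

By Lemma~\ref{lem:edges}, the expected number of ordinary closing steps is at most $2Q/K$.
Hence \ref{E1} has probability at most $1/50+o(1)$.

At any moment when $R$ is admissible, let $\mathcal F$ denote the history together with the labels of the pinned vertices.
By Lemma~\ref{lem:labels}, every triple $S\not\subseteq R$ of seen vertices satisfies
\begin{equation}\label{eq:aligned}
\PP[S\text{ is aligned}\mid\mathcal F]\leq12/b+\PP[G\text{ is not good}\mid\mathcal F].
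\end{equation}
By Lemma~\ref{lem:good}, the last term has expectation at most $e^{-b^{1/4}}$.
We use \eqref{eq:aligned} at $O(Q)$ moments, each time for $Q^{O(1)}$ triples with bounded coefficients.
So this term contributes $o(1)$ in total, and we omit it until the final estimates.

For \ref{E2}, let $uv\notin E$, where $u$ lies in a piece $T$.
A known path from $u$ to $v$ either stays in $T$ or first leaves $T$ along one of at most two edges.
As $T$ is a tree, there are at most three possibilities for the second vertex $u'$ of the path.
If $u$ and $v$ are linked, one of the triples $\{u,u',v\}$ is aligned.
So, given $\mathcal F$, the next step causes \ref{E2} with probability at most $\sum_{uv}36\omega(uv)/b\leq36/b$.
Hence \ref{E2} has probability $O(Q/b)+o(1)$.

Let $Y_0$ be the number of aligned triples that are born, and let $Y_1$ be the number of those which span a known edge at birth.
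By Lemma~\ref{lem:pin}(ii), an update which adds a set $P$ creates $O(L^3\rho^2)$ new triples of pinned vertices.
Only $O(L^2\rho)$ of them span a known edge.
Indeed, either this edge avoids $P$, giving $O(L\rho)$ choices for it and $O(L)$ for the third vertex, or it meets $P$, giving $O(L)$ choices for it and $O(L\rho)$ for the third vertex.

There are $O(\rho)$ non-closing steps which change $R$.
For these, we apply \eqref{eq:aligned} just before the update, when $P$ is already determined.
For closing steps, we argue before the step is made.
For each pair $uv$, the history determines which triples would be born if $uv$ were closed in an ordinary step.
Let $S$ be one of these.
Whether $S$ is aligned depends only on the labels.
So, by Lemma~\ref{lem:edges} and \eqref{eq:aligned}, the probability given $\mathcal F$ that $S$ is aligned and the next step is an ordinary closing step at $uv$ is at most $(12/b)\cdot2\omega(uv)/K$.
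The sum of $2\omega(uv)/K$ over all pairs and steps is at most $2Q/K\leq\rho$.
We conclude that
\begin{equation}\label{eq:Y}
\EE[Y_0]=O(L^3\rho^3/b)+o(1)\qquad\text{and}\qquad\EE[Y_1]=O(L^2\rho^2/b)+o(1).
\end{equation}
The probability of \ref{E3} is at most $\EE[Y_1]$.

For \ref{E4}, condition on the labels of all vertices, and consider any triple $S$ from the moment of its birth.
Each pair is the subject of at most one pair step.
Hence the sum of $\omega(uv)$ over all steps and all pairs $uv\subseteq S$ is always at most $3+2Q/b\leq4$.
By Lemma~\ref{lem:edges}, given any history, the probability of a further ordinary closing step inside $S$ is at most $8/K$.
Applying this twice shows that \ref{E4} has probability at most $64\,\EE[Y_0]/K^2$.

By \eqref{eq:Y}, the explorer therefore wins with probability at most
\[
\frac1{50}+o(1)+O\left(\frac Qb+\frac{L^2Q^2}{K^2b}+\frac{L^3Q^3}{K^5b}\right)=\frac1{50}+o(1)+O(c)\leq\frac1{10}.\qedhere
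\]
\end{proof}

\subsection{A denser system}\label{sec:composed}

When $K$ is small, the bound in Theorem~\ref{thm:lift} is only about $b^{1/3}$.
For systems this dense, it is better to place a copy of $H$ in each block.
Here we can afford to reveal all labels of seen vertices.

\begin{proposition}\label{prop:composed}
There is $c'=c'(F)>0$ such that the random $(M^2,b^2)$-system $H[H]$ is $Q$-hard for $Q\coloneqq\lfloor c'b/(\log M)^3\rfloor$.
\end{proposition}

\begin{proof}
In each block containing it, a vertex has a \emph{position} in $V(H)$, given by the random bijections which define that block.
A sampling step at $v$ can be carried out by choosing uniformly a neighbouring type, then a block containing $v$, and then one of the $b$ lines through $v$ in this block.
We \emph{open} a block when it is first chosen in this way, or when a pair step first concerns two of its vertices with distinct labels.
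At most $Q$ blocks are opened, and every known edge lies in an open block.
We reveal the labels of all seen vertices and their positions in all open blocks, as soon as possible.

All this can be generated as the game proceeds.
If a sampling step leads to a position not occupied by a seen vertex, it returns a uniformly random unseen name of the right type, which receives the chosen label and position.
All other labels and positions are drawn uniformly without replacement when they are needed.
As in Lemma~\ref{lem:edges}, each step adds a vertex with a prescribed label with conditional probability at most $2/b$.
So with probability $1-o(1)$, no label is ever shared by more than $\log M$ seen vertices.
We stop if this fails.

Until then, at most $k\log M$ positions are revealed in each open block.
Each of them takes a prescribed value with conditional probability at most $\max\{1/b,1/(M-\log M)\}\leq2/b$.
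At most $(k\log M)^2$ values make it collinear with two earlier positions in the same block.
A win requires three collinear positions in an open block, so it has probability at most $o(1)+2Q(k\log M)^3/b\leq1/10$.
\end{proof}

\section{Testing $F$-freeness in general graphs}\label{sec:testing}

We first turn hard systems into lower bounds for testers.
To deal with two-sided error we use random double covers, a device which appears for triangles in~\cite{AKKR}; a similar parity argument is used in~\cite{GR}.
Let $f\coloneqq|V(F)|$, $A\coloneqq4f^2k^2$ and $\eps_F\coloneqq A^{-2}$.

\begin{lemma}\label{lem:reduction}
Let $n$ be sufficiently large and $1\leq d\leq n/10$.
Suppose that there is a $Q$-hard random clean $(N,D)$-system $G$ with
\[
Q\leq D,\qquad D\geq d/(2A)\qquad\text{and}\qquad AN\max\{1,D/d\}\leq n.
\]
Then $q_F(n,d,\eps_F)\geq Q/30$.
If $D\leq d/A$, then also $q^*_F(n,d,\eps_F)\geq Q/30$.
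\end{lemma}

\begin{proof}
View $G$ on the set $V$ of names.
For each line $\ell$ and each $v\in\ell$, choose $\tau(\ell,v)\in\ZZ_2$ independently and uniformly.
For $\eta\in\{0,1\}$ and an edge $uv$ on the line $\ell$, let
\[
\sigma_\eta(uv)\coloneqq\tau(\ell,u)+\tau(\ell,v)+\eta.
\]
Define $G_\eta$ on $V\times\ZZ_2$ by joining $(u,\alpha)$ to $(v,\alpha+\sigma_\eta(uv))$ for all edges $uv$ and all $\alpha\in\ZZ_2$.

In $G_0$, each line gives rise to two copies of $F_0$, so $G_0$ contains $2ND$ edge-disjoint copies of $F_0$.
On the other hand, $F_0$ has no homomorphism to $G_1$.
Indeed, suppose that it has one.
Taking types gives an automorphism of $F_0$, so after composing with its inverse we may assume that each $i\in[k]$ is sent to a vertex of type $i$.
As $G$ is clean, the image of the cycle $1,\dots,g$ projects to a cycle inside one line of $G$.
The values of $\sigma_1$ on this cycle sum to $g=1$ in $\ZZ_2$, so it is not the projection of a cycle of length $g$ in $G_1$, a contradiction.

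Replace each vertex of $G_\eta$ by $f$ twins, and take $t\coloneqq\lfloor n/(AN\max\{1,D/d\})\rfloor\geq1$ disjoint identical copies of the result.
This graph has $2fktN\leq n/2$ vertices, at most $f^2k^2tND\leq nd/4$ edges, and maximum degree at most $fkD$.
On new vertices, add a fixed bipartite graph of maximum degree at most $4d$ so as to obtain a graph $G'_\eta$ with $n$ vertices and $\lfloor nd/2\rfloor$ edges.
Order the neighbours of each vertex independently and uniformly at random.
Since $G'_1$ has a homomorphism to $G_1$, it is $F$-free.
Each blown-up copy of $F_0$ contains $F$, so $G'_0$ contains $2tND\geq n\min\{D,d\}/A\geq\eps_Fnd/2$ edge-disjoint copies of $F$.
Thus $G'_0$ is $\eps_F$-far from being $F$-free.
If $D\leq d/A$, both graphs have maximum degree at most $4d$.

Consider an algorithm making at most $Q/30$ queries.
An explorer can simulate it on $G'_\eta$ if it is told the value of $\sigma_\eta$ on each known edge.
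Degrees are determined by types, and the added bipartite graph is known.
A pair query takes at most three steps.
One sampling step yields a uniformly random neighbour in $G'_\eta$.
To answer a new neighbour query, the explorer repeats this until it obtains a neighbour which has not yet been listed at the queried vertex.
Each attempt succeeds with probability at least $1/2$, as $Q\leq D$.
So each query takes at most three steps in expectation.

On a set of edges which contains no cycle inside a line, the values of $\sigma_\eta$ are independent and uniform, for both values of $\eta$.
So let the explorer assign a fresh random bit to each new edge.
Until it wins, this single simulation is faithful to both $G'_0$ and $G'_1$.
It needs more than $Q$ steps with probability at most $1/10$, by Markov's inequality, and it wins within $Q$ steps with probability at most $1/10$.
Hence the probabilities that the algorithm accepts $G'_0$ and $G'_1$ differ by at most $1/5$.
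For an $\eps_F$-tester they would differ by at least $1/3$.
\end{proof}

\subsection{A lower bound for sparser graphs}

In what follows, $C$ is a sufficiently large constant depending on $F$, the integer $n$ is sufficiently large, and
\[
\xi\coloneqq e^{C\sqrt{\log n}}.
\]
Taking $d=n^{2/3}/\xi$ in part (i) of the next theorem gives \eqref{eq:main}.

\begin{theorem}\label{thm:sparse}
Let $F$ be a non-bipartite graph and let $C\leq d\leq n^{2/3}/\xi$. Then
\begin{enumerate}[label=(\roman*)]
\item $q^*_F(n,d,\eps_F)=\Omega(d)$, and
\item $q_F(n,d,\eps_F)\geq(nd)^{2/5}/\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
For large $b$, apply Theorem~\ref{thm:lift} with $K\coloneqq\lceil L\sqrt b\rceil$.
The minimum in its statement is then $b$.
So we obtain a $\lfloor cb\rfloor$-hard clean $(N,b)$-system with $N=b^{3/2}e^{O(\sqrt{\log b})}$.

For (i), let $b\coloneqq\lfloor d/A\rfloor$.
Then $AN\leq n\xi^{-3/2}e^{O(\sqrt{\log n})}\leq n$, and Lemma~\ref{lem:reduction} applies.

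For (ii), let $b\coloneqq\lfloor(nd)^{2/5}\xi^{-1/2}\rfloor$.
Since $(nd)^{2/5}\geq d\xi^{3/5}$, we have $b\geq d$.
Moreover, $ANb/d\leq n\xi^{-5/4}e^{O(\sqrt{\log n})}\leq n$.
So Lemma~\ref{lem:reduction} gives $q_F(n,d,\eps_F)\geq\lfloor cb\rfloor/30\geq(nd)^{2/5}/\xi$.
\end{proof}

If the maximum degree is $O(d)$, triangle-freeness can be tested with $O_\eps(d)$ queries by comparing the neighbourhoods of the ends of a few random edges~\cite{AKKR}.
So, for every fixed $\eps\leq\eps_{K_3}$, we have $q^*_{K_3}(n,d,\eps)=\Theta_\eps(d)$ throughout the range of Theorem~\ref{thm:sparse}.

\subsection{A lower bound for denser graphs}\label{sec:denser}

For larger $d$ there is no room for fibres of size $\sqrt d$, and the other two terms in Theorem~\ref{thm:lift} become relevant.

\begin{theorem}\label{thm:dense}
Let $F$ be a non-bipartite graph and let $n^{2/3}/\xi\leq d\leq n/\xi$. Then
\[
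q^*_F(n,d,\eps_F)\geq\frac1\xi\max\left\{\min\left\{d,\frac n{d^{1/2}},\frac{n^{5/3}}{d^{4/3}}\right\},\ d^{1/2}\right\}.
\]
\end{theorem}

\begin{proof}
For the first term, let $b\coloneqq\lfloor d/A\rfloor$ and $K\coloneqq\lfloor n/(AM)\rfloor$.
Then $(n/d)e^{-O(\sqrt{\log n})}\leq K\leq2n/d$, and hence $(\log M)^2\leq K\leq b^{2/3}$.
As $AMK\leq n$ and $L=e^{O(\sqrt{\log n})}$, the bound follows from Theorem~\ref{thm:lift} and Lemma~\ref{lem:reduction}.

For the second term, let $b\coloneqq\lfloor\sqrt{d/A}\rfloor$.
Then $d/(2A)\leq b^2\leq d/A$ and $AM^2\leq de^{O(\sqrt{\log n})}\leq n$.
The bound follows from Proposition~\ref{prop:composed} and Lemma~\ref{lem:reduction}.
\end{proof}

\begin{corollary}\label{cor:all}
Let $F$ be a non-bipartite graph. Then $q_F(n,d,\eps_F)\geq n^{4/9}/\xi$ for all $1\leq d\leq n/\xi$.
\end{corollary}

\begin{proof}
For $d\leq n^{1/9}$ we use the standard bound $\Omega(\sqrt{n/d})$ (see \cite{AKKR} and \cite[Proposition~4.1]{EJKO}).
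This is obtained by placing all edges on a random set of $O(\sqrt{nd})$ vertices, as either a bipartite graph or an almost complete graph.
For $n^{1/9}\leq d\leq n^{2/3}/\xi$ we use Theorem~\ref{thm:sparse}(ii).
For larger $d$, Theorem~\ref{thm:dense} gives at least $n^{7/15}/\xi$ if $d\leq n^{9/10}$, and at least $n^{9/20}/\xi$ otherwise.
\end{proof}

\subsection{An upper bound}

Our tester looks for a triangle among the ends of short random walks from one vertex, and so needs only a bounded number of random edges.
We use the result of Eden, Narayanan and T\v etek~\cite{ENT}, building on~\cite{ER}, that a uniformly random edge of a graph with $n$ vertices and $m$ edges can be sampled with $O(n/\sqrt m)$ queries in expectation.

\begin{theorem}\label{thm:upper}
For every $\eps>0$ and $d\geq1$, there is a one-sided error $\eps$-tester for triangle-freeness in $n$-vertex graphs of average degree $d$ which makes $O_\eps(\sqrt{n/d}+(nd)^{4/9})$ queries.
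\end{theorem}

\begin{proof}
We may assume that $m\coloneqq nd/2$ is large.
Let $\theta\coloneqq m^{4/9}$ and $s\coloneqq\lceil\lambda m^{2/9}\rceil$, where $\lambda$ is large in terms of $\eps$.
Call a vertex \emph{heavy} if its degree exceeds $\theta$, and \emph{light} otherwise.
In one trial, we sample a uniformly random ordered edge $(v,v')$.
If $v$ is light, we test each neighbour of $v$ for adjacency to $v'$.
If $v$ is heavy, we sample $s$ independent random neighbours of $v$, and the ends of a Poisson$(s)$ number of independent two-step random walks from $v$.
We then query all pairs of sampled vertices.
We reject if we find a triangle.
A trial uses $O_\eps(n/\sqrt m+m^{4/9})$ queries in expectation.
It suffices to show that it rejects an $\eps$-far input with probability $\Omega_\eps(1)$.
Indeed, we can then run $O_\eps(1)$ trials, and accept if the number of queries exceeds a large constant times this bound.

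An $\eps$-far graph contains at least $\eps m/3$ edge-disjoint triangles.
If at least half of them have a light vertex, then a trial rejects with probability at least $\eps/6$.
So suppose that there is a family $\mathcal T$ of at least $\eps m/6$ edge-disjoint triangles with only heavy vertices.
Colour their edges red, and let $\eta\coloneqq\eps^2/16$.
Say that $y$ is \emph{reachable} from $v$ if a two-step random walk from $v$ ends at $y$ with probability at least $\eta\deg(y)/(2m)$.

Let $v$ be distributed as in the trial, and let $(v,x,y)$ be a random walk from $v$.
Given $x$, the vertices $v$ and $y$ are independent random neighbours of $x$.
By the Cauchy--Schwarz inequality, $vx$ and $xy$ are both red with probability at least $(\eps/2)^2=4\eta$.
If $xy$ is red, define $z$ by $xyz\in\mathcal T$.
The probability that $y$ is not reachable from $v$ is at most $\eta$.
The map $(v,x,y)\mapsto(v,x,z)$ is a probability-preserving involution on walks with $xy$ red, so the same bound holds for $z$.
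Thus, with probability at least $2\eta$, the vertex $v$ is heavy, $xy$ is red, and $y,z$ are reachable from $v$.

It follows that, with probability at least $\eta$, the vertex $v$ is heavy and this event has conditional probability at least $\eta$ given $v$.
Fix such a $v$.
Call a neighbour $x$ of $v$ \emph{rich} if there are at least $\eta\theta/4$ triangles $xyz\in\mathcal T$ with $y,z$ reachable from $v$.
By averaging, at least an $\eta/2$ proportion of the neighbours of $v$ are rich.
As $s=o(\theta)$, with probability at least $1/2$ the sampled neighbours include $r\coloneqq\lceil\eta s/8\rceil$ distinct rich vertices.
Let $Z$ be the graph formed by the corresponding edges $yz$ for these $r$ vertices.
Since $\mathcal T$ is edge-disjoint, $Z$ has $e\geq r\eta\theta/4$ edges and maximum degree at most $r$.

Each vertex of $Z$ is heavy and reachable from $v$.
So the vertices of $Z$ occur as ends of our two-step walks independently, each with probability at least $1-e^{-s\eta\theta/(2m)}\geq p\coloneqq s\eta\theta/(4m)$.
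By monotonicity, we may assume that all these probabilities equal $p$.
The number of edges of $Z$ with both ends sampled then has mean $ep^2$ and variance at most $ep^2+2erp^3$.
By Chebyshev's inequality, it is zero with probability at most
\[
\frac1{ep^2}+\frac{2r}{ep}=O_\eps\left(\frac{m^2}{s^3\theta^3}+\frac m{s\theta^2}\right)=O_\eps(\lambda^{-3}+m^{-1/9})\leq\frac12.
\]
Hence the trial finds a triangle with probability at least $\eta/4$.
\end{proof}

For $1\leq d\leq n^{1/17}$ the first term dominates, so $q_{K_3}(n,d,\eps)=\Theta_\eps(\sqrt{n/d})$ in this range for every sufficiently small fixed $\eps$.
Theorem~\ref{thm:upper} gives $O_\eps(n^{4/5})$ queries whenever $d\leq n^{4/5}$.
For $d\geq n^{4/5}$, querying a random induced subgraph gives a tester with $O_\eps(n^{4/3}/d^{2/3})$ queries (see \cite{AKKR} and \cite[Theorem~4.8]{EJKO}).
Together with Theorem~\ref{thm:sparse}, this shows that, for every sufficiently small fixed $\eps>0$,
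\[
n^{2/3}e^{-O(\sqrt{\log n})}\leq\max_{1\leq d\leq n-1}q_{K_3}(n,d,\eps)=O_\eps(n^{4/5}).
\]

\end{document}
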